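# Łojasiewicz inequalities and uniqueness of blowups at shrinkers with arbitrary ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** Existing uniqueness theorems for non-compact singularities of mean curvature flow start from a description of the ends of the shrinker. No such description is known above dimension two. We prove a finite dimensional reduction, and a gradient Łojasiewicz inequality with an error of arbitrarily high order, near every shrinker of bounded geometry, in any dimension and codimension. It follows that a Type I singularity has a unique blowup whenever the rescaled flow approaches the set of its blowups at some polynomial rate. The same holds if one blowup has at most one Jacobi field besides rotations, is integrable, or is obstructed at some finite order. At any Type I singularity where uniqueness fails, the blowups modulo rotations form a set of smaller dimension than the space of formal deformations.

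## 0. Introduction

We prove uniqueness theorems for blowups of mean curvature flow (MCF) that require no knowledge of the blowup at infinity.

Simon's method [Si] reduces uniqueness to the study of an analytic function on the space of Jacobi fields. For a non-compact shrinker the reduction breaks down, because Jacobi fields are unbounded and nearby surfaces are not entire graphs. Colding and Minicozzi [CM2] overcame this for round cylinders by using their special geometry. We show that the reduction survives to every finite order at every shrinker of bounded geometry.

This does not settle uniqueness at all Type I singularities. The remaining case is one where the reduced function has non-isolated formal critical points and the flow approaches its limit set more slowly than any power of the rescaled time.

### 0.1. Tangent flows

By a MCF we mean an $n$-dimensional integral Brakke flow $M_t$ in $\mathbf R^N$, with entropy at most $\lambda_0$, that is smooth near each point of Gaussian density one; see [W], [SW]. Put the singular point at the origin of space-time, and let $\mu_\tau$ be the area measure of $e^{\tau/2}M_{-e^{-\tau}}$. Set
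$$\rho=(4\pi)^{-n/2}e^{-|x|^2/4},\qquad F(\mu)=\int\rho\,d\mu,\qquad \phi=\mathbf H+\tfrac12x^\perp .$$
The rescaled flow $\mu_\tau$ has velocity $\phi$ and decreases $F$, by [H]. Shrinkers are the solutions of $\phi=0$. On measures of entropy at most $\lambda_0$, weak convergence is metrized by
$$\mathbf d(\mu,\nu)=\sup\Big\{\int\zeta\rho\,d(\mu-\nu)\ :\ |\zeta|+|D\zeta|\le1\Big\}.$$
Let $\Omega$ be the set of *blowups*, that is, of subsequential limits of $\mu_\tau$ as $\tau\to\infty$. These are the time $-1$ slices of the tangent flows. The set $\Omega$ is compact and connected, and $F$ has a constant value $\Theta$ on it. Uniqueness means that $\Omega$ is a point.

Let $\mathcal S(r_0)$ be the set of smooth properly embedded shrinkers with reach at least $r_0$, meaning that each point within distance $r_0$ of the shrinker has a unique nearest point on it. They are always given multiplicity one. A shrinker has *bounded geometry* if it lies in some $\mathcal S(r_0)$.

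We call the singularity *Type I* if, for $t<0$, $M_t$ is smooth and closed with reach at least $r_0\sqrt{-t}$. Then $\Omega\subset\mathcal S(r_0)$. For embedded hypersurfaces this is the usual condition $|A|^2\le C/|t|$. Indeed, the least distance in $\mathbf R^N$ between points at intrinsic distance at least $c\sqrt{-t}$ is non-decreasing, by the maximum principle, whenever it is below $\frac c2\sqrt{-t}$.

On a shrinker $\Sigma$ of bounded geometry, the space $\mathcal K$ of Jacobi fields in Gaussian $L^2$ is finite dimensional. It contains the space $\mathcal R$ of fields that come from rotations. We use three notions.

- The *nullity* of $\Sigma$ is $\dim\mathcal K-\dim\mathcal R$.
- $\Sigma$ is *formally rigid* if every non-zero formal solution $\sum_{j\ge1}s^ju_j$ of the shrinker equation for graphs over $\Sigma$, with coefficients of polynomial growth, has its first non-zero coefficient in $\mathcal R$.
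- $\Sigma$ is *integrable* if there is a continuous family $\Gamma_v$ in some $\mathcal S(r_0)$, defined for small $v\in\mathcal K$, that on each compact set is the graph over $\Sigma$ of $v+o(|v|)$ in $C^1$.

**Theorem 0.1.** *The blowup is unique in each of the following cases.*

1. *Every blowup has bounded geometry, as at any Type I singularity, and $\mathbf d(\mu_\tau,\Omega)\le C\tau^{-\alpha}$ for some $\alpha>0$.*
2. *One blowup has bounded geometry and is formally rigid or integrable.*
3. *The singularity is Type I and one blowup has nullity at most one.*

In (1) the distance is to the whole set $\Omega$, the exponent may be arbitrarily small, and nothing is assumed about Jacobi fields. At spatial scale $r$, the required rate is only $|\log r|^{-\alpha}$. Round cylinders are formally rigid because of their second order obstruction ([CM3], [Z]), so (2) contains the uniqueness theorem of [CM2]. In (3) we do not know whether a Łojasiewicz inequality without error term holds.

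In Section 2 we attach to $\Sigma$ a formal power series on $\mathcal K$. The dimension of its critical locus in a complement of $\mathcal R$ is the *formal dimension* $\kappa(\Sigma)$. It is at most the nullity, and it is smaller as soon as there is an obstruction at any order.

**Theorem 0.2.** *Suppose that a Type I singularity has more than one blowup, and let $\Sigma$ be any of them. Then, in a slice through $\Sigma$ transverse to the rotations, $SO(N)\,\Omega$ has topological dimension less than $\kappa(\Sigma)$.*

*In particular, if one blowup at a Type I singularity has $\kappa\le1$, then all blowups are congruent.*

### 0.2. Earlier work

For minimal cones with smooth links, uniqueness is due to Allard and Almgren [AA] in the integrable case and to Simon [Si] in general. For MCF it was proved by Schulze [Sc] for closed shrinkers, by Colding and Minicozzi [CM2], [CM3] for round cylinders, by Chodosh and Schulze [CS] for asymptotically conical shrinkers, and by Zhu [Z] for cylinders with a second order obstruction.

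The preprint [O], which builds on [BK], treats all first singularities of embedded surfaces in $\mathbf R^3$, where the ends are conical or round cylindrical. See [FH] for minimal cones as tangent flows, and [FL], [Li] for Ricci flow. In all of these results the model has an explicit form at infinity.

Several of our tools come from this literature.

- Finite Taylor jets, compactly supported constraints and the formal real Nullstellensatz are used in [O] for surfaces. Expansions at cylinders appear in [Z] and [BL].
- Controlling the graphical region by applying monotonicity to a distance function follows [LSS] and [G].
- Case (3) is modeled on convergence theorems for gradient-like systems with one neutral direction, [HR], [BP]. Its proof uses a three interval lemma of the kind introduced by Simon.

### 0.3. A finite dimensional model

Let $f$ be a smooth function on $\mathbf R^m$. Let $x(\tau)$ be a bounded negative gradient flow line with limit set $\Omega$, and normalize $f$ to vanish on $\Omega$. The Łojasiewicz inequality [L] can fail for $f$, but it holds for each Taylor polynomial of $f$. So for each $z\in\Omega$ and each $k$ there are $\theta>0$ and $C$ with
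$$|f(x)|\le C\big(|\nabla f(x)|^{1+\theta}+|x-z|^k\big).$$
The constants depend on $z$. By Baire's theorem they are uniform on some relatively open part of $\Omega$, and there we may take $z$ to be the point nearest to $x$. If the distance to $\Omega$ decays like a power of $\tau$ and $k$ is large, the error is negligible. The flow line is then trapped when it visits that part of $\Omega$ at a late time.

### 0.4. The Łojasiewicz inequality

Given $T$, define $\delta(\tau)$ by
$$\delta(\tau)^2=F(\mu_{\tau-T})-F(\mu_{\tau+T}).$$

**Theorem 0.3.** *For each $k$ there is $T=T(k)$ with the following property. If $\Sigma$ is any shrinker of bounded geometry, then there are $\theta,\sigma>0$ and $C$ so that every rescaled MCF on $[\tau-T,\tau+T]$ with $\mathbf d(\mu_\tau,\Sigma)+\delta(\tau)\le\sigma$ satisfies*
$$|F(\mu_\tau)-F(\Sigma)|\le C\big(\delta(\tau)^{1+\theta}+\mathbf d(\mu_\tau,\Sigma)^k\big).$$

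This follows from the reduction in Proposition 3.1, which is uniform over nearby shrinkers. Below, $C$ may depend on $n,N,r_0,\lambda_0,k,T$ and $\Sigma$.

## 1. Graphical estimates near a general shrinker

In this section we show that a flow that is $\epsilon$-close to a shrinker is a graph over it out to a radius where the Gaussian is any prescribed power of $\epsilon$.

Let $\Gamma\in\mathcal S(r_0)$, with $r_0\le1$. The reach bounds $|A|$, and interior estimates for the flow $\sqrt{-t}\,\Gamma$ bound each $|\nabla^jA|$. Hence $x^\perp=-2\mathbf H$ is bounded with all its derivatives. The set $\mathcal S(r_0)$ is compact, and weak convergence in it is locally smooth convergence. Its members have bounded entropy by [CM1], and we assume this bound is at most $\lambda_0$.

With $\mathcal L=\Delta-\frac12\nabla_{x^T}$, we have on $\Gamma$
$$\mathcal L|x|^2=2n-|x|^2.\tag{1.1}$$
By the minimum principle, each component of $\Gamma\cap B_R$ therefore meets $\overline B_{\sqrt{2n}}$.

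For $0\le\zeta\le1$, Brakke's inequality applied to $\zeta$ and to $1-\zeta$ gives
$$\Big|\int\zeta\rho\,d(\mu_{\tau_2}-\mu_{\tau_1})\Big|\le\int_{\tau_1}^{\tau_2}\!\!\int|D\zeta||\phi|\rho\,d\mu_\tau\,d\tau+F(\mu_{\tau_1})-F(\mu_{\tau_2}).\tag{1.2}$$
It also gives $\int_{\tau_1}^{\tau_2}\!\int|\phi|^2\rho\le F(\mu_{\tau_1})-F(\mu_{\tau_2})$. So any two slices in $[\tau-T,\tau+T]$ are within $C\delta(\tau)$ of each other in the metric $\mathbf d$.

Call a time $s$ in this interval *good* if $\mu_s$ is an integral varifold with $\int|\phi|^2\rho\,d\mu_s\le\delta(\tau)^2$. Every subinterval of length one contains a good time.

### 1.1. The distance function

Let $d$ be the distance to $\Gamma$ and $\pi$ the nearest point projection. Let $w$ be a smooth non-decreasing function of $d^2$ that equals $d^2$ for $d\le r_0/4$ and is constant for $d\ge r_0/2$. Then $|Dw|^2\le Cw$. Set
$$D_\Gamma(\mu)^2=\int w\rho\,d\mu\le C\,\mathbf d(\mu,\Gamma).$$
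For an $n$-plane $P$ at $x$, let $\mathrm{tilt}=|P-T_{\pi(x)}\Gamma|$ if $d\le r_0/4$, and $\mathrm{tilt}=1$ otherwise.

**Lemma 1.3.** *For every $x$ and $P$,*
$$\operatorname{tr}_PD^2w-\tfrac12\langle x,Dw\rangle\ge\tfrac12\,\mathrm{tilt}^2-Cw .$$

*Proof.* Write $x=p+d\nu$ with $p=\pi(x)$. Where $d\le r_0/4$, the Hessian $D^2w$ is twice the identity on the normal space at $p$, and is $-2d\langle A,\nu\rangle+O(d^2)$ on the tangent space. Thus
$$\operatorname{tr}_PD^2w=\mathrm{tilt}^2-2d\langle\mathbf H,\nu\rangle+O(d\,\mathrm{tilt}+d^2),\qquad \tfrac12\langle x,Dw\rangle=d\langle p,\nu\rangle+d^2 .$$
The shrinker equation cancels $-2d\langle\mathbf H,\nu\rangle$ against $d\langle p,\nu\rangle$, and the claim follows. Where $d\ge r_0/4$, the left side is bounded because $p^\perp$ is bounded, and $w$ is bounded below. ∎

**Lemma 1.4.** *If $h>0$, $x\in\operatorname{spt}\mu_{s_0+h}$ and $p=e^{-h/2}x$, then*
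$$w(x)\le C_h\,e^{|p|^2/4}\,D_\Gamma(\mu_{s_0}),$$
*where $C_h$ is locally bounded for $h\in(0,\infty)$.*

*Proof.* By Lemma 1.3, $(-t)^Cw(x/\sqrt{-t})$ is a subsolution of the heat equation on any MCF. The density at $x$ is at least one, so the weighted monotonicity formula gives
$$w(x)\le C_h\int w(y)\,e^{-|y-p|^2/4}\,d\mu_{s_0}(y).$$
By Cauchy–Schwarz, the integral is at most
$$\Big(\int w^2e^{-|y|^2/4}\Big)^{1/2}\Big(e^{|p|^2/2}\int e^{-|y-2p|^2/4}\Big)^{1/2}.$$
Now use the bounds on $w$ and on the entropy. ∎

### 1.2. The graphical scale

**Proposition 1.5.** *Given $K\ge1$, there are $T=T(K)$ and $\sigma>0$ so that the following holds. Suppose that $\Gamma\in\mathcal S(r_0)$, $s\in[\tau,\tau+1]$, $\epsilon>0$, and*
$$\mathbf d(\mu_\tau,\Gamma)\le\sigma,\qquad D_\Gamma(\mu_s)+\delta(\tau)\le\epsilon\le\sigma .$$
*Set $R^2=K\log(1/\epsilon)$. Then $\mu_s$ agrees in $B_{R+3}$ with the multiplicity one graph of a normal field $u$ on $\Gamma\cap B_{R+4}$, and $\|u\|_{C^2}\le\epsilon^{1/4}$.*

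*Proof.* Set $r^2=\log(1/\epsilon)$. Choose $T\ge2$ so that $e^{-(T-1)/2}(R+6)\le r/2$ whenever $r\ge1$. It is enough to take any sequence of data with $\sigma\to0$ and prove the conclusion far along it. We suppress the index.

*Step 1: Multiplicity one at an earlier time.* Fix a good time $s_0\in[\tau-T,\tau-T+1]$. Applying (1.2) to $w$ gives $D_\Gamma\le C\epsilon$ on the whole interval $[\tau-T,\tau+T]$. The first variation formula for the field $\rho\,Dw$ is
$$\int\big(\operatorname{tr}_PD^2w-\tfrac12\langle x,Dw\rangle\big)\rho\,d\mu_{s_0}=-\int\langle Dw,\phi\rangle\rho\,d\mu_{s_0}.$$
With Lemma 1.3 it gives $\int\mathrm{tilt}^2\rho\,d\mu_{s_0}\le C\epsilon^2$. Since $\rho\ge\epsilon/C$ on $B_{2r}$,
$$\int_{B_{2r}}\big(w+\mathrm{tilt}^2+|\phi|^2\big)\,d\mu_{s_0}\le C\epsilon .$$
On $\mu_{s_0}$ we have $|x^\perp|\le C+|x|\,\mathrm{tilt}$, and $r^2\epsilon\to0$. So $\mathbf H=\phi-x^\perp/2$ is bounded in $L^2$ on unit balls in $B_{2r}$.

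Translate by any points $p\in B_{3r/2}$ at bounded distance from $\Gamma$. By Allard's compactness theorem, $\mu_{s_0}-p$ subconverges to an integral varifold with mean curvature locally in $L^2$. It is supported in the smooth limit of $\Gamma-p$, so its multiplicity is locally constant.

Let $\chi\ge0$ be a bump function supported in $B_{r_0/2}$ with $\chi(0)>0$. It follows that the ratio
$$m(p)=\int\chi(x-p)\,d\mu_{s_0}\Big/\int_\Gamma\chi(x-p)$$
is within $o(1)$ of an integer, uniformly for $p\in\Gamma\cap B_{3r/2}$. It is continuous in $p$, and it tends to one on $\overline B_{\sqrt{2n}}$ because $\mathbf d(\mu_{s_0},\Gamma)\to0$. Each component of $\Gamma\cap B_{3r/2}$ meets that ball. Hence $m\to1$ uniformly.

*Step 2: Flowing forward.* Undo the rescaling so that $s_0$ becomes $t=-1$. Given $q\in\operatorname{spt}\mu_s\cap B_{R+6}$, translate by $p=e^{-(s-s_0)/2}q\in B_{r/2}$. The flows $\sqrt{-t}\,\Gamma-p$ subconverge smoothly to a MCF $\Gamma^\infty_t$. The given flows subconverge to an integral Brakke flow $\nu_t$, by [I].

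By Lemma 1.4, $\nu_t$ is supported in $\Gamma^\infty_t$. By Step 1, $\nu_{-1}=\Gamma^\infty_{-1}$. For almost every $t$ the multiplicity of $\nu_t$ is a locally constant integer, and Brakke's inequality does not allow it to jump up. It is therefore at most one.

The local regularity theorem [W], [SW] now shows that, in a ball of fixed size about $q$, $\mu_s$ is a single graph over $\Gamma$ with bounds on all derivatives. This is uniform in $q$. Lemma 1.4 bounds the height of the graph by $C\epsilon^{3/8}$.

The points of $\Gamma\cap B_{R+5}$ covered by these graphs form an open and closed set. It contains $\Gamma\cap\overline B_{\sqrt{2n}}$, so it is everything. Interpolating between the height and the higher derivatives gives the $C^2$ bound. ∎

## 2. Analysis on the shrinker

In this section we construct the formal reduced function. Norms are Gaussian, and $\|\cdot\|$ is the $L^2$ norm. The Jacobi operator on normal fields is
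$$Lv=\mathcal Lv+\tfrac12v+\langle v,A_{ij}\rangle A_{ij}.$$

### 2.1. Linear estimates

Let $\Gamma\in\mathcal S(r_0)$. Multiplying (1.1) by $|v|^2$ and integrating by parts gives
$$\big\||x|\,v\big\|\le C\|v\|_{W^{1,2}}.\tag{2.1}$$
So $W^{1,2}$ embeds compactly in $L^2$, and $L:W^{2,2}\to L^2$ is bounded. The Hessian of $|x|^2$ on $\Gamma$ is bounded, so the drift Bochner formula gives
$$\|\nabla^2v\|^2\le\|\mathcal Lv\|^2+C\int\big(|\nabla v|^2+(1+|x|)|v||\nabla v|\big)\rho .$$
Together with (2.1), this yields
$$\|v\|_{W^{2,2}}\le C\big(\|Lv\|+\|v\|\big).\tag{2.2}$$
Thus $L$ is self-adjoint on $W^{2,2}$ and has discrete spectrum.

Now fix $\Sigma\in\mathcal S(r_0)$. Choose an orthonormal basis $e_1,\dots,e_m$ of $\mathcal K$ whose first $m_0$ members span $\mathcal R$. For $i\le m_0$, write $e_i=(\xi_ix)^\perp$ with $\xi_i\in\mathfrak{so}(N)$. Choose $\zeta_1,\dots,\zeta_m\in C_c^\infty(\mathbf R^N)$ with $\int_\Sigma\langle D\zeta_i,e_j\rangle\rho=\delta_{ij}$, and define coordinates
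$$b_i(\mu)=\int\zeta_i\,\rho\,d\mu .$$

By the implicit function theorem, each $\mu$ near $\Sigma$ has a rotation $g(\mu)=\exp(\sum y_i\xi_i)$ near the identity that moves it into the *slice*
$$\{\mu:\ b_i(\mu)=b_i(\Sigma)\text{ for }i\le m_0\}.$$
The rotation $g(\mu)$ is continuous in $\mu$ and is the identity on the slice.

On $\Gamma\in\mathcal S(r_0)$, define $B_\Gamma:W^{2,2}\oplus\mathbf R^m\to L^2\oplus\mathbf R^m$ by
$$B_\Gamma(v,\lambda)=\Big(Lv+\sum_i\lambda_i(D\zeta_i)^\perp,\ \Big(\int_\Gamma\langle v,D\zeta_i\rangle\rho\Big)_i\Big).$$
Let $\mathcal P$ be the space of smooth normal fields all of whose derivatives grow at most polynomially.

**Lemma 2.3.** *There is a neighborhood $\mathcal U$ of $\Sigma$ in $\mathcal S(r_0)$ on which $B_\Gamma$ has a uniformly bounded inverse. The inverse preserves $\mathcal P\oplus\mathbf R^m$, with growth bounds that are uniform in $\Gamma$.*

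*Proof.* The operator is Fredholm of index zero. If $B_\Sigma(v,\lambda)=0$, pairing with each $e_j$ gives $\lambda=0$. Then $v\in\mathcal K$, and the second component gives $v=0$.

Suppose that $\Gamma_i\to\Sigma$ and that $B_{\Gamma_i}(v_i,\lambda_i)\to0$ for unit vectors $(v_i,\lambda_i)$. By (2.2), $\|v_i\|+|\lambda_i|$ is bounded below. By (2.1), no $L^2$ mass escapes to infinity. A limit is then a non-zero element of $\ker B_\Sigma$, which is impossible. This proves the first claim.

For the second, suppose that $v\in W^{2,2}$ and $Lv=g\in\mathcal P$. Kato's inequality gives $\mathcal L|v|\ge-c_0|v|-|g|$ weakly. By (1.1), if $j$ and then $R_0$ are large,
$$(\mathcal L+c_0)|x|^{2j}\le-|x|^{2j}\quad\text{outside }B_{R_0}.$$
Choose $A_0$ so that $A_0|x|^{2j}$ exceeds $|g|$ outside $B_{R_0}$ and exceeds $|v|$ on $\partial B_{R_0}$. Let $h=(|v|-A_0|x|^{2j})_+$ outside $B_{R_0}$, and $h=0$ inside.

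Testing with $h$ gives $\|\nabla h\|^2\le c_0\|h\|^2$. Then (2.1) gives $R_0^2\|h\|^2\le C\|h\|^2$, so $h=0$ when $R_0$ is large. Elliptic estimates on balls of radius $c(1+|x|)^{-1}$ bound the derivatives. ∎

### 2.2. The formal reduced function

Let $\Gamma\in\mathcal U$. For the graph of a small normal field $u$,
$$F(u)=\int_\Gamma J(x,u,\nabla u)\,e^{-\frac12\langle x^\perp,u\rangle-\frac14|u|^2}\rho ,$$
where $J$ is the relative area element. The formula for $b_i(u)$ has the extra factor $\zeta_i(x+u)$. Since $A$ and $x^\perp$ are bounded with all their derivatives, so are these integrands.

Let $\mathcal M(u,\lambda)$ be minus the $L^2$ gradient of $F-\lambda\cdot b$. It has the form
$$\mathcal M(u,\lambda)=\alpha(x,u,\nabla u,\lambda)\,\nabla^2u+\beta(x,u,\nabla u,\lambda).\tag{2.4}$$
Here $\alpha$ and its derivatives are bounded, while $\beta$ and its derivatives are $O(1+|x|)$. By the first variation formula, $|\mathcal M(u,0)|$ is comparable to $|\phi|$ on the graph. Put
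$$\mathcal N(u,\lambda)=\big(\mathcal M(u,\lambda),\ b(u)-b(\Gamma)\big).$$
Then $\mathcal N(0)=0$ and $d\mathcal N(0)=B_\Gamma$.

Using Lemma 2.3 one degree at a time, we find unique formal power series $U(a)$ and $\Lambda(a)$ in $a\in\mathbf R^m$, without constant terms, such that
$$\mathcal N(U(a),\Lambda(a))=(0,a).$$
The coefficients of $U$ lie in $\mathcal P$. So we can integrate term by term to define
$$f_\Gamma(a)=F(U(a))\in\mathbf R[[a]].$$
The equations give $df_\Gamma=\Lambda\cdot d\,b(U)=\Lambda\cdot da$. Thus $\nabla f_\Gamma=\Lambda$, and $f_\Gamma(0)=F(\Gamma)$.

The coefficients of $f_\Gamma$ are continuous in $\Gamma$. Indeed, the uniform growth bounds let us pass to limits in the recursion, and its solution is unique. When $\Gamma=\Sigma$, the linear part of $U$ is $\sum a_ie_i$.

With these choices fixed, the *formal dimension* $\kappa(\Sigma)$ is the Krull dimension of
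$$\mathbf R[[a]]\big/\big(\partial_1f_\Sigma,\dots,\partial_mf_\Sigma,\ a_1,\dots,a_{m_0}\big).$$

## 3. The reduction and the gradient Łojasiewicz inequality

The series $f_\Gamma$ need not converge. The next proposition shows that each of its truncations still governs the flow.

**Proposition 3.1.** *Given $k\ge1$, there are $T=T(k)$, $\sigma>0$ and $C$ so that the following holds. Let $\Gamma\in\mathcal U$, and let $p_\Gamma$ be the truncation of $f_\Gamma$ at degree $k+1$. Suppose that $\mathbf d(\mu_\tau,\Gamma)+\delta(\tau)\le\sigma$. Let $s\in[\tau,\tau+1]$ be good, and set $a=b(\mu_s)-b(\Gamma)$ and $\delta=\delta(\tau)$. Then*
$$D_\Gamma(\mu_s)\le C(|a|+\delta),\tag{3.2}$$
$$|\nabla p_\Gamma(a)|\le C(\delta+|a|^{k+1}),\tag{3.3}$$
$$|F(\mu_s)-p_\Gamma(a)|\le C(\delta^2+|a|^{k+1}).\tag{3.4}$$

*Proof.* *Step 1: Two approximate solutions.* Take a small $\epsilon>D_\Gamma(\mu_s)+\delta$, and apply Proposition 1.5 with $K=8(k+2)$. Then $|a|\le C\epsilon^{1/4}$. Moreover $R^je^{-R^2/8}\le C_j\epsilon^{k+1}$ for every $j$.

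Let $\psi$ be a cutoff that equals one on $B_{R+1}$ and is supported in $B_{R+2}$. Let $U^k$ and $\Lambda^k=\nabla p_\Gamma$ be the truncations at degree $k$. Set
$$z_0=(\psi u,0),\qquad z_1=(\psi U^k(a),\Lambda^k(a)).$$
Since $U^k$ grows polynomially and $R$ is logarithmic in $\epsilon$, both have $C^2$ norm at most $\epsilon^{1/5}$.

Put $\eta=\delta+|a|^{k+1}+\epsilon^{k+1}$. We claim that
$$\|\mathcal N(z_i)-(0,a)\|\le C\eta\qquad(i=0,1).\tag{3.5}$$
The region outside $B_{R+1}$ contributes at most $C\epsilon^{k+1}$. Inside, the bound for $z_0$ holds because $s$ is good and $b(\psi u)=b(\mu_s)$. The bound for $z_1$ follows from Taylor's theorem, since the remainder is at most $C|a|^{k+1}(1+|x|)^C$ pointwise.

*Step 2: The two are close.* By (2.4), along the segment from $z_0$ to $z_1$ the operator $d\mathcal N-B_\Gamma$ has norm at most $CR\,\epsilon^{1/5}$. This is small, so Lemma 2.3 and (3.5) give
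$$\|\psi u-\psi U^k(a)\|_{W^{2,2}}+|\nabla p_\Gamma(a)|\le C\eta .\tag{3.6}$$
In particular, $D_\Gamma(\mu_s)\le C\|\psi u\|+C\epsilon^{k+1}\le C(|a|+\eta)$.

*Step 3: The Gaussian area.* The function
$$\mathcal G(u,\lambda)=F(u)-\lambda\cdot\big(b(u)-b(\Gamma)-a\big)$$
has gradient $(0,a)-\mathcal N$. By (3.5) and (3.6), this gradient is $O(\eta)$ along the segment. Hence $|\mathcal G(z_0)-\mathcal G(z_1)|\le C\eta^2$.

The entropy bound gives $\mathcal G(z_0)=F(\mu_s)+O(\epsilon^{k+1})$. Taylor's theorem gives $\mathcal G(z_1)=p_\Gamma(a)+O(|a|^{k+1}+\epsilon^{k+1})$.

Finally, let $\epsilon$ decrease to $D_\Gamma(\mu_s)+\delta$. Step 2 gives $\epsilon\le C(|a|+\delta+\epsilon^{k+1})$, and hence $\epsilon\le C(|a|+\delta)$. All three estimates follow. ∎

*Proof of Theorem 0.3.* Take $\Gamma=\Sigma$. The classical inequality [L] for the polynomial $p_\Sigma$ gives $\theta\in(0,1]$ such that
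$$|p_\Sigma(a)-F(\Sigma)|\le C|\nabla p_\Sigma(a)|^{1+\theta}$$
for small $a$. Combine this with (3.3) and (3.4). Then use $|a|\le C(\mathbf d(\mu_\tau,\Sigma)+\delta)$ and $|F(\mu_\tau)-F(\mu_s)|\le\delta^2$. ∎

The error term disappears when $\nabla p_\Gamma$ controls a power of $|a|$.

**Corollary 3.7.** *Take $k=2q$ in Proposition 3.1. Suppose that $0<\theta\le1$ and*
$$|a|^q\le A_1|\nabla p_\Gamma(a)|,\qquad|p_\Gamma(a)-F(\Gamma)|\le A_1|\nabla p_\Gamma(a)|^{1+\theta}.\tag{3.8}$$
*If $|a|$ is small depending on $A_1$, then*
$$D_\Gamma(\mu_s)^q\le C\delta\qquad\text{and}\qquad|F(\mu_s)-F(\Gamma)|\le C\delta^{1+\theta},$$
*where $C$ also depends on $A_1$.*

*Proof.* By (3.3), $|a|^q\le C(\delta+|a|^{2q+1})$, so $|a|^q\le C\delta$. Insert this in (3.2)–(3.4). ∎

## 4. Uniqueness of tangent flows

In this section we prove the first two cases of Theorem 0.1. Set $E(\tau)=F(\mu_\tau)-\Theta$, which decreases to zero.

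### 4.1. A convergence criterion

**Lemma 4.1.** *Let $\Sigma\in\Omega$ and $0<\theta\le1$. Suppose that*
$$E(\tau)\le C\big(\delta(\tau)^{1+\theta}+\tau^{-3}\big)$$
*whenever $\tau$ is large and $\mu_\tau$ lies in a fixed neighborhood of $\Sigma$. Then $\Omega=\{\Sigma\}$.*

*Proof.* Let $\tau_j=\tau_0+2Tj$, $E_j=E(\tau_j-T)$ and $\delta_j=\delta(\tau_j)$, so that $\delta_j^2=E_j-E_{j+1}$. While $\mu_{\tau_j}$ is in the neighborhood, $E_j\le C(\delta_j^{1+\theta}+\tau_j^{-3})$. So either $\delta_j\le E_j^{1/2}\le C\tau_j^{-3/2}$, or
$$\delta_j\le C\,(E_j-E_{j+1})\,E_j^{-\frac1{1+\theta}}\le C\Big(E_j^{\frac\theta{1+\theta}}-E_{j+1}^{\frac\theta{1+\theta}}\Big).$$
The distance traveled up to the first exit from the neighborhood is therefore at most $C(E_0^{\theta/(1+\theta)}+\tau_0^{-1/2})$. We can take $\tau_0$ arbitrarily large with $\mu_{\tau_0}$ arbitrarily near $\Sigma$. So there is no exit, and $\mu_\tau\to\Sigma$. ∎

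### 4.2. Polynomial approach to the set of blowups

*Proof of Theorem 0.1(1).* Fix $k\ge3/\alpha$ and $T=T(k)$. Let $\Omega_j$ be the set of $\Gamma\in\Omega$ such that
$$E(\tau)\le j\big(\delta(\tau)^{1+1/j}+\mathbf d(\mu_\tau,\Gamma)^k\big)\quad\text{for all }\tau\ge j .$$
Each $\Omega_j$ is closed. Each $\Gamma\in\Omega$ lies in some $\Omega_j$: use Theorem 0.3 when $\mu_\tau$ is near $\Gamma$, and the boundedness of $E$ otherwise.

By Baire's theorem, there are $j$, $\sigma>0$ and $\Sigma\in\Omega$ such that $\Omega_j$ contains every point of $\Omega$ within $2\sigma$ of $\Sigma$. If $\mathbf d(\mu_\tau,\Sigma)<\sigma$, then a point of $\Omega$ nearest to $\mu_\tau$ lies in $\Omega_j$. Hence $E(\tau)\le C(\delta(\tau)^{1+1/j}+\tau^{-3})$, and Lemma 4.1 applies. ∎

### 4.3. Formally rigid and integrable shrinkers

**Lemma 4.2.** *Let $\Sigma\in\Omega\cap\mathcal S(r_0)$. Suppose that $b$ maps every neighborhood of $\Sigma$ in $\mathcal S(r_0)$ onto a neighborhood of $b(\Sigma)$. Then $\Omega=\{\Sigma\}$.*

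*Proof.* Apply (3.4), with $k=1$, to the constant rescaled flow given by a shrinker $\Gamma'$. Since $\nabla p_\Gamma(0)=0$, we get
$$|F(\Gamma')-F(\Gamma)|\le C|b(\Gamma')-b(\Gamma)|^2$$
for $\Gamma,\Gamma'\in\mathcal S(r_0)$ near $\Sigma$. So, on these shrinkers, $F$ is a function of $b$ with zero derivative on a ball about $b(\Sigma)$. Thus $F=\Theta$ on all of them that are close enough to $\Sigma$.

If $\tau$ is large and $\mu_\tau$ is near $\Sigma$, take a good time $s\in[\tau,\tau+1]$ and such a $\Gamma$ with $b(\Gamma)=b(\mu_s)$. Then (3.4) gives $E(\tau)\le C\delta(\tau)^2$, and Lemma 4.1 applies. ∎

*Proof of Theorem 0.1(2).* If $\Sigma$ is integrable, then $b(\Gamma_v)=b(\Sigma)+v+o(|v|)$. Brouwer's theorem gives the hypothesis of Lemma 4.2.

Suppose that $\Sigma$ is formally rigid. We use the formal real Nullstellensatz [R, Chapter IV]. It says that if $h\in\mathbf R[[a]]$ vanishes on every real formal arc through $0$ on which an ideal $I$ vanishes, then $h^{2l}+\sum h_i^2\in I$ for some $l$ and some $h_i\in\mathbf R[[a]]$.

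Take $I=(\nabla f_\Sigma,a_1,\dots,a_{m_0})$. If $I$ vanished on a non-zero arc $a(s)$, then $U(a(s))$ would solve the shrinker equation formally, with leading coefficient outside $\mathcal R$. So there is no such arc, and we may take $h=|a|^2$.

Set $q=4l$ and $k=2q$. Truncating the resulting identity gives $|a|^q\le C|\nabla p_\Sigma(a)|$ for small $a$ with $a_1=\dots=a_{m_0}=0$. Together with [L], this is (3.8).

If $\tau$ is large and $\mu_\tau$ is near $\Sigma$, take a good time $s\in[\tau,\tau+1]$ and rotate the flow by $g(\mu_s)$. This does not change $E$ or $\delta$. Corollary 3.7 gives $E(\tau)\le C\delta(\tau)^{1+\theta}$, and Lemma 4.1 applies. ∎

## 5. The set of blowups at a Type I singularity

In this section the singularity is Type I and $\Sigma\in\Omega$ is fixed.

### 5.1. The dimension bound

*Proof of Theorem 0.2.* Let $\kappa=\kappa(\Sigma)$. For a linear map $\ell:\mathbf R^m\to\mathbf R^\kappa$, set
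$$I_\Gamma=(\nabla f_\Gamma,\ a_1,\dots,a_{m_0},\ \ell).$$
For generic $\ell$, the ideal $I_\Sigma$ has finite codimension $q$ in $\mathbf R[[a]]$. Let $\mathfrak m$ be the maximal ideal. The coefficients of $f_\Gamma$ are continuous, so $I_\Gamma+\mathfrak m^{q+1}$ has codimension at most $q$ for $\Gamma$ near $\Sigma$. Then $I_\Gamma+\mathfrak m^i=I_\Gamma+\mathfrak m^{i+1}$ for some $i\le q$. Nakayama's lemma gives $\mathfrak m^q\subset I_\Gamma$.

Let $\hat\Omega$ be the intersection of $SO(N)\,\Omega$ with the slice and with a closed ball about $\Sigma$ on which this holds. Take $k=2q$ and
$$V=\{a:\ a_1=\dots=a_{m_0}=0,\ \ell(a)=0\}.$$
Let $Z_j$ be the set of $\Gamma\in\hat\Omega$ for which (3.8) holds, with $A_1=j$ and $\theta=1/j$, for all $a\in V$ with $|a|\le1/j$. These sets are closed. They cover $\hat\Omega$, by the previous paragraph and [L].

Suppose that $\dim\hat\Omega\ge\kappa$. By the sum theorem for dimension [HW], some $Z_j$ contains compact sets $Z$ of arbitrarily small diameter with $\dim Z\ge\kappa$. If the diameter is small, Corollary 3.7 applied to constant flows shows that $\ell\circ b$ is injective on $Z$. Its image is then a $\kappa$-dimensional subset of $\mathbf R^\kappa$, so it has an interior point $\ell(b(\Gamma_0))$ with $\Gamma_0\in Z$; see [HW]. After one fixed rotation of the flow, we may assume that $\Gamma_0\in\Omega$.

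Let $\tau$ be large with $\mu_\tau$ near $\Gamma_0$. Take a good time $s\in[\tau,\tau+1]$ and rotate the flow by $g(\mu_s)$, which is near the identity. There is $\Gamma\in Z$ with $\ell(b(\Gamma))=\ell(b(\mu_s))$, so that $b(\mu_s)-b(\Gamma)\in V$. Since $F(\Gamma)=\Theta$, Corollary 3.7 gives $E(\tau)\le C\delta(\tau)^{1+1/j}$. By Lemma 4.1 the blowup is unique, contrary to assumption. Hence $\dim\hat\Omega<\kappa$.

Finally, suppose that $\kappa\le1$ and that there is more than one blowup. Then $\Sigma$ has arbitrarily small neighborhoods $W$ in $\hat\Omega$ that are both open and closed. The set $SO(N)\,W$ is compact. It is open in $SO(N)\,\Omega$ because $\mu\mapsto g(\mu)\mu$ is continuous. Since $SO(N)\,\Omega$ is connected, the two sets agree. Letting $W$ shrink shows that $\Omega\subset SO(N)\,\Sigma$. ∎

### 5.2. Nullity one

Nullity zero implies formal rigidity, so we assume that $m=m_0+1$. For integers $j$, set
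$$N_j^2=\int_j^{j+1}\|\phi\|^2\,d\tau,\qquad\Delta_j=b_m(\mu_{j+1})-b_m(\mu_j).$$
Then $N_j\to0$, and $|\Delta_j|+\mathbf d(\mu_j,\mu_{j+1})\le CN_j$.

Along the smooth rescaled flow, $\nabla^\perp_\tau\phi=L\phi$ and $\mathcal L|x|^2=2n-|x|^2+2\langle x,\phi\rangle$. Since $|A|$ is bounded, these give
$$\frac d{d\tau}\|\phi\|^2\le\int\big(C|\phi|^2-2|\nabla\phi|^2-|\phi|^4\big)\rho,\tag{5.1}$$
$$\big\||x|\phi\big\|^2\le C\int\big(|\phi|^2+|\nabla\phi|^2+|\phi|^4\big)\rho .\tag{5.2}$$
If some $N_j$ vanishes, the flow is constant from then on. So we may assume that the ratios $Q_j=N_{j+1}/N_j$ are defined.

**Lemma 5.3.** *There are $\gamma,c,\sigma>0$ so that the following hold when $j$ is large and $\mathbf d(\mu_j,\Sigma)\le\sigma$.*

*(a) For $\beta=e^{\pm\gamma}$, if $Q_j\ge\beta$, then $Q_{j+1}\ge\beta$.*

*(b) If $Q_j,\dots,Q_{j+3}\in[e^{-\gamma},e^\gamma]$, then $|\Delta_{j+2}|\ge cN_{j+2}$, and $\Delta_{j+2}$ and $\Delta_{j+3}$ have the same sign.*

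*Proof.* Consider a sequence $j\to\infty$ with $\mu_j\to\Sigma$ and $Q_j\ge e^{-\gamma}$. By (5.1) and parabolic estimates, $\phi(\cdot,j+t)/N_{j+1}$ subconverges locally smoothly on $\Sigma\times(0,\infty)$. The limit $\varphi$ solves $\partial_t\varphi=L\varphi$ and lies in $L^2_{\rm loc}W^{1,2}$. By (5.1) and (5.2), no $L^2$ mass escapes to infinity on compact subintervals of $[1,\infty)$.

Let $\hat N_i^2=\int_i^{i+1}\|\varphi\|^2\,dt$. Then $\hat N_i=\lim N_{j+i}/N_{j+1}$ for $i\ge1$, while $\hat N_0\le\liminf N_j/N_{j+1}$. Expanding in eigenfunctions $Lv=\lambda v$ gives
$$\hat N_i^2=\sum_\lambda h_\lambda e^{2\lambda i},\qquad h_\lambda\ge0 .$$
Choose $\gamma$ smaller than every non-zero $|\lambda|$.

If (a) fails along such a sequence, then $\hat N_1=1$, $\hat N_0\le\beta^{-1}$ and $\hat N_2\le\beta$. This is impossible, since
$$\beta^2\hat N_0^2-2\hat N_1^2+\beta^{-2}\hat N_2^2=\sum h_\lambda e^{2\lambda}\big(\beta e^{-\lambda}-\beta^{-1}e^\lambda\big)^2>0 .$$

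Under the hypothesis of (b), for $i=2,3$ we have
$$\sum h_\lambda e^{2\lambda i}\big(e^\lambda-e^{-\lambda}\big)^2=\hat N_{i-1}^2-2\hat N_i^2+\hat N_{i+1}^2\le C\gamma .$$
So on $[2,4]$ the part of $\varphi$ orthogonal to $\mathcal K$ has $L^2$ norm at most $C\sqrt\gamma$, where $C$ does not depend on $\gamma$.

Since $F$ is rotation invariant, $\phi$ is orthogonal to the rotation fields, and hence so is $\varphi$. Thus $\varphi=\pm e_m+O(\sqrt\gamma)$ in $L^2$ on $[2,4]$, with one fixed sign. Now
$$\frac d{d\tau}b_m(\mu_\tau)=\int\big(\langle D\zeta_m,\phi\rangle-\zeta_m|\phi|^2\big)\rho\,d\mu_\tau .$$
So both $\Delta_{j+2}/N_{j+1}$ and $\Delta_{j+3}/N_{j+1}$ tend to $\pm1+O(\sqrt\gamma)$, with that same sign. This proves (b) once $\gamma$ is fixed small. ∎

*Proof of Theorem 0.1(3).* Consider an interval of large integers $[j,j']$ on which $\mathbf d(\mu_i,\Sigma)\le\sigma$. By (a) it splits into three consecutive parts, on which
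$$Q_i<e^{-\gamma},\qquad e^{-\gamma}\le Q_i<e^\gamma,\qquad Q_i\ge e^\gamma .$$
On the first and last parts, $N_i$ is dominated by a geometric sequence. On the middle part, (b) applies to all but a bounded number of terms. Therefore
$$\sum_{i=j}^{j'-1}N_i\le C\,|b_m(\mu_{j'})-b_m(\mu_j)|+C\sup_{i\ge j}N_i .\tag{5.4}$$
If $\mu_i$ eventually stays within $\sigma$ of $\Sigma$, then $\sum N_i<\infty$ and the flow converges.

Otherwise there are arbitrarily late intervals on which $\mu_i$ enters this ball, comes arbitrarily near $\Sigma$, and leaves the ball. The incoming and outgoing parts subconverge, in the Hausdorff sense, to connected compact sets $Y_-,Y_+\subset\Omega$. Each joins $\Sigma$ to the boundary of the ball.

By (5.4), $\mathbf d(\Gamma,\Gamma')\le C|b_m(\Gamma)-b_m(\Gamma')|$ for $\Gamma,\Gamma'\in Y_-\cup Y_+$. Suppose that a point of $Y_-$ and a point of $Y_+$ have the same value of $b_m$. Then (5.4) shows that the length of the path between them tends to zero, so both equal $\Sigma$. Hence $b_m(Y_-)$ and $b_m(Y_+)$ are non-degenerate intervals on opposite sides of $b_m(\Sigma)$.

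We obtain a Lipschitz curve $\Gamma_t\in\mathcal S(r_0)$, defined for small $|t|$, with $\Gamma_0=\Sigma$ and
$$b(\Gamma_t)-b(\Sigma)=(h(t),t),\qquad|h(t)|\le C|t| .$$
For small $y\in\mathbf R^{m_0}$, rotate $\Gamma_t$ by $\exp\big(\sum(y_i-h_i(t))\xi_i\big)$. This gives a continuous family of shrinkers in $\mathcal S(r_0)$ with coordinates
$$b(\Sigma)+(y,t)+o(|y|+|t|).$$
By Brouwer's theorem, the hypothesis of Lemma 4.2 holds. So $\mu_\tau\to\Sigma$, which contradicts the repeated exits. ∎
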